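\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\dr}{\hat d}

\begin{document}

\title{Cyclic subgroups and rapid decay for one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated one-relator group has \emph{property RD} if and only if each of its cyclic subgroups has polynomial relative growth, and that this happens exactly when its cyclic subgroups are at most polynomially distorted. Hence amenable subgroups of superpolynomial relative growth are the only obstruction to rapid decay in this class, and CAT(0) and biautomatic one-relator groups have property RD. The analytic tool is a Haagerup inequality for relatively hyperbolic groups in which the radius of the support enters only through its logarithm. It lets us cross a Magnus splitting even when the base group is exponentially distorted.
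\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection{Around the obstruction to property RD}
Let $G$ be a finitely generated group, with word length $|\cdot|_G$ and balls $B_G(r)$. It has \emph{property RD} if there are $K,D>0$ such that
\[
\|f\|_{op}:=\sup_{\|v\|_2=1}\|f*v\|_2\leq K(1+r)^D\|f\|_2
\]
whenever $f$ is supported in $B_G(r)$. This holds for free groups \cite{Ha}, for hyperbolic groups \cite{Jo,dlH}, and for groups hyperbolic relative to subgroups with property RD \cite{DS}.

A subgroup $Z$ has \emph{polynomial relative growth} if $|Z\cap B_G(r)|$ is bounded by a polynomial in $r$. An infinite cyclic subgroup $\langle z\rangle$ is \emph{at most polynomially distorted} if $|k|$ is bounded by a polynomial in $|z^k|_G$. The polynomials may depend on the subgroup.

If $Z$ is amenable, the indicator function of $Z\cap B_G(r)$ has operator norm $|Z\cap B_G(r)|$. So property RD forces amenable subgroups to have polynomial relative growth \cite{Jo}. The converse fails for finitely generated groups \cite{Sa}. For finitely presented groups, the survey \cite{Ch} records this as the only known obstruction. We solve the following problem.

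\begin{problem}
Which one-relator groups have property RD? Is the growth of amenable subgroups the only obstruction?
\end{problem}

\subsection{From hyperbolic groups to one-relator groups}
One-relator groups with torsion are hyperbolic \cite{Ne}, and so are those without Baumslag--Solitar subgroups \cite{OA}. Kharlampovich and Miasnikov \cite{KM} recently determined the universal relatively hyperbolic structure of a torsion-free one-relator group. Together with \cite{DS}, this gives property RD when the peripheral subgroups are abelian. It says nothing about property RD for the peripheral subgroups themselves, and the whole group may be peripheral.

The other natural approach is induction along the Magnus hierarchy, each step of which is an HNN extension. Chatterji and Gautero \cite{CG} proved that property RD is stable in polynomially distorted graphs of groups. However, the base of a Magnus splitting can be exponentially distorted even in a hyperbolic group, as happens for hyperbolic free-by-cyclic one-relator groups. A ball of radius $r$ then contains elements of the base of length $e^{cr}$, and property RD for the base gives only an exponential bound.

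\subsection{Results}
\subsubsection{One-relator groups}

\begin{theorem}\label{main}
For a finitely generated one-relator group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ has property RD.
\item Every amenable subgroup of $G$ has polynomial relative growth.
\item Every cyclic subgroup of $G$ has polynomial relative growth.
\item Every infinite cyclic subgroup of $G$ is at most polynomially distorted.
\end{enumerate}
\end{theorem}

Cyclic subgroups of semihyperbolic groups are undistorted \cite{AB}, so we obtain:

\begin{coro}
A finitely generated one-relator group which embeds in a semihyperbolic group has property RD. In particular, CAT(0) one-relator groups and biautomatic one-relator groups have property RD.
\end{coro}

\subsubsection{A combination theorem}
Throughout, the trivial group counts as cyclic.

\begin{defi}
A subgroup $U$ of a relatively hyperbolic group $H$ is \emph{of Magnus type} if it is free of finite rank and relatively quasiconvex, if it meets each conjugate of a peripheral subgroup in a cyclic group, and if $U\cap hUh^{-1}$ is cyclic for all $h\in H\setminus U$.
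\end{defi}

\begin{theorem}\label{comb}
Let $H$ be a finitely generated torsion-free relatively hyperbolic group with property RD, whose infinite cyclic subgroups are at most polynomially distorted. Let $\varphi:A\to B$ be an isomorphism between subgroups of Magnus type, and let
\[
G=\langle H,t\mid tat^{-1}=\varphi(a),\ a\in A\rangle .
\]
If every cyclic subgroup of $G$ has polynomial relative growth, then $G$ has property RD and its infinite cyclic subgroups are at most polynomially distorted.
\end{theorem}

No flaring or acylindricity is assumed, and $G$ need not be relatively hyperbolic.

\subsubsection{A Haagerup inequality}
For a finite subset $S$ of a group, let $T(S)$ be the best constant in
\[
\sum_{abc=1}f(a)g(b)h(c)\leq T(S)\|f\|_2\|g\|_2\|h\|_2
\]
for non-negative $f,g,h$ supported in $S$. For an element $a$ of a relatively hyperbolic group, let $\ell(a)$ be its relative length and $\theta(a)$ its \emph{twist}, defined in Subsection \ref{twists}. In a free group, $\theta(a)$ is, up to a constant, the largest $k$ such that $a$ contains a non-empty subword $w^k$.

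\begin{theorem}\label{haag}
Let $H$ be a finitely generated torsion-free relatively hyperbolic group with property RD. There are $K,D>0$ such that, if $S\subset H$ is finite and symmetric and $\ell(a)\leq R$, $\theta(a)\leq\theta$ for all $a\in S$, then
\[
T(S)\leq K\log^3(2+|S|)\,\log(2+R)\,(1+\theta)^D .
\]
\end{theorem}

Several ingredients have precedents. Sorting by Gromov products and then using Cauchy--Schwarz with a multiplicity bound is the scheme of \cite{Ha,Jo,dlH}, and of \cite{Bo} on the boundary. Lemma \ref{centroid} is a form of Sapir's relative centroid argument \cite{Sa}; for its use on trees compare \cite{CG}. Our marks adapt the heavy paths of \cite{ST}. The role of periodic words is familiar from Razborov's product theorem \cite{Ra}, and Lemma \ref{cost} is in the spirit of Mitra's retraction \cite{Mi}. The structure theory of one-relator groups that we use, including one theorem of the preprint \cite{KM}, is stated in Subsection \ref{onerel}.

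\subsection{Organization of the paper}
Section \ref{sec2} collects the preliminaries. Section \ref{sec3} estimates a Hankel form, from which Theorem \ref{haag} is deduced in Section \ref{sec4}. Section \ref{sec5} compares twists in $H$ with twists in a subgroup of Magnus type, and Section \ref{sec6} bounds the twists of elements that are short in $G$. Theorems \ref{comb} and \ref{main} are proved in Section \ref{sec7}. Section \ref{sec8} gives an algebraic criterion when the base is hyperbolic.

\section{Preliminaries}\label{sec2}
The constants $K$, $D$ and those in $O(\cdot)$ depend only on the groups and their generating sets, unless stated otherwise. They may change from line to line.

\subsection{Triangles}
A \emph{triangle} in a group $\Gamma$ is a triple $(x,y,z)$ modulo left translation. Its \emph{labels} are $x^{-1}y$, $y^{-1}z$, $z^{-1}x$. For a finite family $\mathcal T$ of triangles, let $\|\mathcal T\|$ be the best constant in
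\[
\sum_{\mathcal T}f(x^{-1}y)g(y^{-1}z)h(z^{-1}x)\leq\|\mathcal T\|\,\|f\|_2\|g\|_2\|h\|_2,\qquad f,g,h\geq0 .
\]
It is subadditive under unions. It equals $T(S)$ for the family of all triangles with labels in $S$.

\begin{lemma}\label{trilinear}
$\Gamma$ has property RD if and only if $T(B_\Gamma(r))$ is polynomially bounded.
\end{lemma}
\begin{proof}
Necessity is clear. Conversely, let $f\geq0$ be supported in $B_\Gamma(r)$, $r\geq1$, and let $F=f^**f$. Then $\|F\|_2\leq Kr^D\|f\|_2^2$, and the convolution powers of $F$ satisfy $\|F^{2^{k+1}}\|_2\leq K(2^kr)^D\|F^{2^k}\|_2^2$. Therefore
\[
\|f\|_{op}^2=\lim_k\|F^{2^k}\|_2^{2^{-k}}\leq\|F\|_2\prod_{k\geq0}\big(K(2^kr)^D\big)^{2^{-k-1}}\leq K'r^{2D}\|f\|_2^2 .
\]
For general $f$, use $\|f\|_{op}\leq\||f|\|_{op}$.
\end{proof}

\begin{lemma}\label{centroid}
Suppose that to each $(x,y,z)\in\mathcal T$ we assign $p,q,s\in\Gamma$ such that $(xp,yq,zs)$ has its labels in $S_0$. Suppose that at most $N$ pairs $(p,q)$ occur with a given label $x^{-1}y$, and likewise for $(q,s)$ and $y^{-1}z$, and for $(s,p)$ and $z^{-1}x$. Then $\|\mathcal T\|\leq N^{3/2}T(S_0)$.
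\end{lemma}
\begin{proof}
Put $f_{pq}(a)=f(paq^{-1})$ if $(p,q)$ occurs with the label $paq^{-1}$, and $f_{pq}(a)=0$ otherwise. Then $\sum_{p,q}\|f_{pq}\|_2^2\leq N\|f\|_2^2$. Define $g_{qs}$ and $h_{sp}$ in the same way. The sum over $\mathcal T$ is at most
\[
T(S_0)\sum_{p,q,s}\|f_{pq}\|_2\|g_{qs}\|_2\|h_{sp}\|_2 .
\]
The last sum is the trace of a product of three matrices, so it is at most the product of their Hilbert--Schmidt norms.
\end{proof}

\subsection{Relatively hyperbolic groups}
Let $H$ be torsion-free, generated by a finite symmetric set $X$, and hyperbolic relative to a finite family $\mathcal P$ of infinite subgroups. We allow $\mathcal P=\varnothing$ and $\mathcal P=\{H\}$. Write $d$ and $|\cdot|$ for the word metric and word length. The relative Cayley graph has additional edges labelled by the elements of the groups $P\in\mathcal P$. Its metric $\dr$ is hyperbolic, and we put $\ell(a)=\dr(1,a)$.

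Geodesics and Gromov products $(y|z)_x$ refer to $\dr$, with $(a|b)=(a|b)_1$. The expression \emph{$K$-close} always refers to the locally finite metric $d$. A subgroup $U$ is \emph{relatively quasiconvex} if, for some $\sigma$, all vertices of geodesics with endpoints in $U$ are $\sigma$-close to $U$.

We use the following standard facts.
\begin{enumerate}
\item[(R1)] There is $\nu$ such that each vertex on a side of a geodesic triangle is $\nu$-close to a vertex on one of the other sides \cite[Theorem 3.26]{O1}.
\item[(R2)] Each vertex of a geodesic is $K$-close to a vertex of any quasi-geodesic with the same endpoints, where $K$ depends on the quasi-geodesic constants \cite[Proposition 3.15]{O1}.
\item[(R3)] Let $Y=gP$ with $P\in\mathcal P$, and let $x',y'$ be $\dr$-nearest points of $Y$ to $x,y$. If a geodesic from $x$ to $y$ has a $P$-edge in $Y$, the ends of that edge are $K$-close to $x'$ and $y'$ respectively. If it has none, $d(x',y')\leq K$. This is a form of bounded coset penetration \cite[Theorem 3.23]{O1}.
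\item[(R4)] An element $z\neq1$ not conjugate into a member of $\mathcal P$ is loxodromic. It lies in a unique maximal cyclic subgroup \cite[Theorem 4.3]{O2}, and its stable translation length is at least a fixed $\tau_0>0$ \cite[Theorem 4.25]{O1}.
\end{enumerate}
We take for $\nu$ a positive integer such that also $(a|c)\geq\min\{(a|b),(b|c)\}-\nu$ for all $a,b,c$. Every point of $[y,z]$ is at $\dr$-distance at least $(y|z)_x$ from $x$, so (R1) gives:
\begin{enumerate}
\item[(R5)] The vertex of $[x,y]$ at time $s\leq(y|z)_x-\nu-1$ is $\nu$-close to a vertex of $[x,z]$, whose time is within $\nu$ of $s$.
\end{enumerate}

\subsection{Twists}\label{twists}
A subgroup $E$ is \emph{elementary} if it is conjugate to a member of $\mathcal P$ (the \emph{parabolic} case), or if it is a maximal cyclic subgroup with a loxodromic generator. Every non-trivial element lies in exactly one elementary subgroup.

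If $E=gPg^{-1}$, let $p_E(x)$ be a $\dr$-nearest point of $gP$ to $x$, and set
\[
\theta_E(x,y)=d(p_E(x),p_E(y)).
\]

Let $E=\langle z\rangle$ be loxodromic, with stable translation length $\tau$. Choose an \emph{axis} $L$, that is, a geodesic line from the repelling to the attracting point of $z$. It exists by (R1) and a diagonal argument applied to $[z^{-N},z^N]$. Let $\pi(x)$ be the time of a $\dr$-nearest vertex of $L$ to $x$. By hyperbolicity, $\pi(z^kx)=\pi(x)+k\tau+O(1)$, uniformly in $E$, $k$ and $x$. Set
\[
k_E(x,y)=\lfloor(\pi(y)-\pi(x))/\tau\rfloor,\qquad\theta_E(x,y)=|k_E(x,y)|.
\]
Another choice of axis changes $k_E$ by $O(1)$. Applying (R1) to the quadrilateral formed by $x$, $y$ and their projections to the axis $z^iL$, we get:
\begin{enumerate}
\item[(R6)] If $v$ is a vertex of $L$ and $\pi(x)+K\leq\pi(z^iv)\leq\pi(y)-K$, then $z^iv$ is $2\nu$-close to a vertex of any geodesic from $x$ to $y$.
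\end{enumerate}

In both cases, up to uniformly bounded additive errors, $\theta_E$ satisfies the triangle inequality and $\theta_{hEh^{-1}}(hx,hy)=\theta_E(x,y)$. Moreover $\theta_E(x,y)\leq K$ if $d(x,y)\leq1$. Here we use (R3) and $\tau\geq\tau_0$.

The \emph{twist} of $h\in H$ is $\theta(h)=\sup_E\theta_E(1,h)$. It is bounded on $X$, and
\begin{equation}\label{subadd}
\theta(hh')\leq\theta(h)+\theta(h')+K .
\end{equation}
By (R3),
\begin{equation}\label{edges}
\text{consecutive vertices of a geodesic from $1$ to $h$ are $(\theta(h)+K)$-close.}
\end{equation}

\section{Counting problem for a Hankel form}\label{sec3}
In this section and the next, $S$, $R$, $\theta$ are as in Theorem \ref{haag} and $n=2+|S|$. For each $a\in H$ fix a geodesic $\gamma_a$ from $1$ to $a$, so that $a\gamma_{a^{-1}}$ is the reverse of $\gamma_a$. Put $[x,y]=x\gamma_{x^{-1}y}$.

For $a\in S$, $s\in\mathbb R$ and $p\in H$ define
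\[
N_a(s)=\#\{\alpha\in S:(a|\alpha)\geq s\},\qquad
S_p=\{\alpha\in S:\gamma_\alpha\text{ has a vertex $\nu$-close to }p\}.
\]
If $p=\gamma_a(s)$, then (R5) and the triangle inequality give
\begin{equation}\label{sandwich}
\{\alpha\in S:(a|\alpha)\geq s+\nu+1\}\subset S_p\subset\{\alpha\in S:(a|\alpha)\geq s-\nu\}.
\end{equation}

\begin{defi}
A pair $(p,q)$ is an \emph{$(i,j)$-cut} of $a=pq^{-1}\in S$ if $p$ is a vertex of $\gamma_a$, so that $q$ is a vertex of $\gamma_{a^{-1}}$, and if
\begin{align*}
2^i\leq N_a<2^{i+1}&\quad\text{on }[\ell(p)-\nu,\ \ell(p)+\nu+1],\\
2^j\leq N_{a^{-1}}<2^{j+1}&\quad\text{on }[\ell(q)-\nu,\ \ell(q)+\nu+1].
\end{align*}
\end{defi}
For such a cut, $2^i\leq|S_p|<2^{i+1}$ and $2^j\leq|S_q|<2^{j+1}$. A single $a$ may have about $R$ cuts, but they cost only a factor $\log R$:

\begin{prop}\label{hankel}
For all $i,j$ and all non-negative $f,\xi,\eta\in\ell^2(H)$,
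\[
\sum_{(i,j)\text{-cuts }(p,q)}f(pq^{-1})\xi(p)\eta(q)\leq K\log(2+R)\sqrt{1+\theta}\ \|f\|_2\|\xi\|_2\|\eta\|_2 .
\]
\end{prop}

\subsection{Scales and windows}
Let $(p,q)$ be an $(i,j)$-cut of $a$, and let $\alpha\in S_p$, $\beta\in S_q$. By \eqref{sandwich},
\begin{equation}\label{band}
\ell(a)-(a^{-1}|\beta)-\nu\leq\ell(p)\leq(a|\alpha)+\nu .
\end{equation}
Call $(a|\alpha)+(a^{-1}|\beta)-\ell(a)$ the \emph{overlap} of $(a,\alpha,\beta)$. Fix a large constant $\rho_0$. The \emph{scale} of $(a,\alpha,\beta)$ is the least $\rho\in\{\rho_0,2\rho_0,4\rho_0,\dots\}$ such that the overlap is less than $2\rho$. Only $O(\log(2+R))$ scales occur.

Fix $\rho$ and divide $[0,\infty)$ into half-open intervals of length $\rho/100$, called \emph{windows}. Let $\mathcal Q$ be the set of quintuples $(a,\alpha,\beta,w,w')$ such that $(a,\alpha,\beta)$ has scale $\rho$ and some $(i,j)$-cut $(p,q)$ of $a$ satisfies
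\[
\alpha\in S_p,\qquad\beta\in S_q,\qquad\ell(p)\in w,\qquad\ell(q)\in w' .
\]

\subsection{Twists bound the multiplicity}
\begin{lemma}\label{mult}
Given $(\alpha,\beta,w,w')$, at most $K(1+\theta)$ elements $a$ complete it to a quintuple of $\mathcal Q$.
\end{lemma}
\begin{proof}
If $\rho=\rho_0$, then $p$ is $\nu$-close to one of boundedly many vertices of $\gamma_\alpha$, and similarly for $q$. So $a=pq^{-1}$ has $O(1)$ values.

Assume $\rho>\rho_0$. The interval $I=[\ell(a)-(a^{-1}|\beta),(a|\alpha)]$ has length at least $\rho$, and it comes within $\nu$ of $w$ by \eqref{band}. Let $w_0=\min w$. For one of the two intervals
\[
J=[w_0+\rho/10,\ w_0+2\rho/5],\qquad J=[w_0-2\rho/5,\ w_0-\rho/10],
\]
the $(\rho/25+\nu+1)$-neighbourhood of $J$ lies in $I$. We fix $J$ and count the corresponding $a$.

Let $s$ be an integer within $\rho/25$ of $J$. By (R5), $\gamma_a(s)$ is $\nu$-close to a vertex of $\gamma_\alpha$ with time within $\nu$ of $s$. It is also $\nu$-close to a vertex of $a\gamma_\beta$ with time within $\nu$ of $\ell(a)-s$. Consequently $\ell(a)$ determines $a$ up to $O(1)$ choices, and
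\begin{equation}\label{align}
\dr\big(\gamma_\alpha(s),\,a\gamma_\beta(\ell(a)-s)\big)\leq4\nu .
\end{equation}

It remains to bound the number $M$ of values of $\ell(a)$. These are integers in $w+w'$, an interval of length $\rho/50$. Fix a constant $m_0$ large compared with $\nu$. We may assume $M>2m_0$. By pigeonhole, two of our elements $a_1,a_2$ satisfy
\[
m_0\leq m:=\ell(a_2)-\ell(a_1)\leq\min\{K\rho/M,\ \rho/50\}.
\]
Let $g=a_2a_1^{-1}$. Using \eqref{align} for $(a_1,s)$ and for $(a_2,s+m)$, we find
\[
\dr\big(g\gamma_\alpha(s),\gamma_\alpha(s+m)\big)\leq8\nu\qquad(s\in J).
\]
If $s,s+m\in J$, the point $x=\gamma_\alpha(s)$ therefore satisfies $|\dr(x,gx)-m|\leq8\nu$ and $(x|g^2x)_{gx}\leq16\nu$. Since $m\geq m_0$, the local-to-global principle for quasi-geodesics shows that $g$ is loxodromic and that $x$ is at bounded $\dr$-distance from the axis of the elementary subgroup $E$ containing $g$.

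Thus $\gamma_\alpha$ comes boundedly near this axis at two points at least $\rho/4$ apart. The generator of $E$ has translation length at most $m+8\nu$. Hence
\[
\theta\geq\theta_E(1,\alpha)\geq\frac{\rho/4-K}{m+8\nu}-1\geq\frac{M}{K'}-1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{hankel}]
The sum to be estimated is at most
\[
2^{-i-j}\sum_{(p,q)}\ \sum_{\alpha\in S_p,\ \beta\in S_q}f(pq^{-1})\xi(p)\eta(q).
\]
We bound the contribution of one scale $\rho$. Let $\tilde\xi(\alpha,w)^2$ be the sum of $\xi(p)^2$ over the $p$ with $\alpha\in S_p$, $\ell(p)\in w$ and $|S_p|<2^{i+1}$. Define $\tilde\eta(\beta,w')$ similarly. Then
\[
\|\tilde\xi\|_2^2\leq2^{i+1}\|\xi\|_2^2,\qquad\|\tilde\eta\|_2^2\leq2^{j+1}\|\eta\|_2^2 .
\]
Distinct cuts of the same $a$ have distinct $p$ and distinct $q$. By Cauchy--Schwarz, the contribution is at most
\[
2^{-i-j}\sum_{\mathcal Q}f(a)\tilde\xi(\alpha,w)\tilde\eta(\beta,w')
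\leq2^{-i-j}\Big(\sum_{\mathcal Q}f(a)^2\Big)^{1/2}\Big(\sum_{\mathcal Q}\tilde\xi(\alpha,w)^2\tilde\eta(\beta,w')^2\Big)^{1/2}.
\]
For fixed $a$, the sets on the right of \eqref{sandwich} are nested. So fewer than $2^{i+1}$ elements $\alpha$ and fewer than $2^{j+1}$ elements $\beta$ occur with $a$. By \eqref{band}, each $(a,\alpha,\beta)$ occurs with $O(1)$ pairs of windows. The first sum is therefore at most $K2^{i+j}\|f\|_2^2$. By Lemma \ref{mult}, the second is at most $K(1+\theta)2^{i+j}\|\xi\|_2^2\|\eta\|_2^2$. Summing over the scales finishes the proof.
\end{proof}

\section{Proof of the Haagerup inequality}\label{sec4}

\subsection{Marked sides}
The \emph{marks} of $a\in S$ are the $O(\log n)$ numbers $\max\{s:N_a(s)\geq2^i\}$, where $1\leq 2^i\leq|S|$. The mark with $i=0$ is $\ell(a)$.

Let $(x,y,z)$ be a triangle with labels in $S$, and put $a=x^{-1}y$. The \emph{central time} of the side $[x,y]$ is the half-integer $c=(y|z)_x$. The side is \emph{marked} if $c$ is within $10\nu$ of a mark of $a$, or if $\ell(a)-c=(x|z)_y$ is within $10\nu$ of a mark of $a^{-1}$. The label of a marked side leaves $O(\log n)$ possibilities for its central time.

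\begin{lemma}\label{two}
At least two sides of each triangle are marked.
\end{lemma}
\begin{proof}
It suffices to show that one of the two sides at $x$ is marked. Let $a=x^{-1}y$, $b=x^{-1}z$ and $c=(a|b)$. The sets counted by $N_a(c+\nu+1)$ and $N_b(c+\nu+1)$ are disjoint. Both lie in the set counted by $N_a(c-\nu)$ and in the set counted by $N_b(c-\nu)$. Assume by symmetry that $N_a(c+\nu+1)\leq N_b(c+\nu+1)$. Then
\[
N_a(c-\nu)\geq\max\{1,\ 2N_a(c+\nu+1)\},
\]
so $a$ has a mark in $[c-\nu,c+\nu+1]$.
\end{proof}

\subsection{Proof of Theorem \ref{haag}}
We distinguish two cases.

\textbf{Case 1: all three sides are marked.}
Let $xp$ be the vertex of $[x,y]$ at time $\max\{\lfloor(y|z)_x\rfloor-\nu-1,\,0\}$. Define $yq\in[y,z]$ and $zs\in[z,x]$ cyclically. By (R5), each of these points is $\nu$-close, on both adjacent sides, to a vertex whose time is within $O(1)$ of the central time. Hence Lemma \ref{centroid} applies with $N=O(\log^2n)$. By \eqref{edges}, we may take $S_0=B_H(K(1+\theta))$. Since $H$ has property RD, this family has norm at most $K(\log n)^3(1+\theta)^D$.

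\textbf{Case 2: one side, say $[x,y]$, is not marked.}
The other two sides are marked, by Lemma \ref{two}. Let $a=x^{-1}y$ and $c=(y|z)_x$. Then $10\nu<c<\ell(a)-10\nu$. There are $i,j$ such that $2^i\leq N_a<2^{i+1}$ within $10\nu$ of $c$, and $2^j\leq N_{a^{-1}}<2^{j+1}$ within $10\nu$ of $\ell(a)-c$. We fix $i,j$, at the cost of a factor $O(\log^2n)$. Put
\[
p_0=\gamma_a(\lfloor c\rfloor-\nu-1),\qquad p=\gamma_a(\lceil c\rceil+\nu+1),
\]
and define $q,s$ by $xp=yq=zs$. Then $(p,q)$ is an $(i,j)$-cut of $a$, and the three labels are $pq^{-1}$, $qs^{-1}$, $sp^{-1}$.

By (R5), $xp$ is $\nu$-close to a vertex of $[y,z]$ near its central time, and $xp_0$ is $\nu$-close to a vertex of $[x,z]$ near its central time. So the label $y^{-1}z$ allows $O(\log n)$ values of $(q,s)$, and the label $z^{-1}x$ allows $O(\log n)$ values of $p_0$.

\emph{Claim: $p_0$ allows only $O(1)$ values of $p$.} Fix one triangle of our family with the given $p_0$, and let $a_0$ be its first label. The set
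\[
\Sigma=\{\alpha\in S:(a_0|\alpha)\geq\ell(p_0)-\nu\}
\]
has fewer than $2^{i+1}$ elements. For any other triangle of the family with this $p_0$ we have $(a|a_0)\geq\ell(p_0)$. Also $(a|\alpha)\geq\ell(p_0)$ for $\alpha\in S_p$, by \eqref{sandwich}. Thus $S_p\subset\Sigma$, while $|S_p|\geq2^i$. Since $\ell(p)-\ell(p_0)$ is bounded, each $\alpha$ lies in $S_p$ for only $O(1)$ of these $p$. Double counting proves the claim.

So $z^{-1}x$ allows $O(\log n)$ values of $(s,p)$. Put $g_s(q)=g(qs^{-1})$ and $h_s(p)=h(sp^{-1})$ when these pairs occur, and $0$ otherwise. Then
\[
\sum_s\|g_s\|_2^2\leq K(\log n)\|g\|_2^2,\qquad\sum_s\|h_s\|_2^2\leq K(\log n)\|h\|_2^2 .
\]
By Proposition \ref{hankel} and Cauchy--Schwarz, the sum over our family is at most
\[
\sum_s\sum_{(i,j)\text{-cuts}}f(pq^{-1})h_s(p)g_s(q)
\leq K(\log n)\log(2+R)\sqrt{1+\theta}\ \|f\|_2\|g\|_2\|h\|_2 .
\]
Adding the two cases proves the theorem. \qed

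\section{Twists in subgroups of Magnus type}\label{sec5}
Let $U\leq H$ be of Magnus type, with quasiconvexity constant $\sigma$, and let $U^\sigma$ be the set of points $\sigma$-close to $U$. Fix a basis of $U$. Write $|\cdot|_U$ for the length in its Cayley tree and $[u,u']_U$ for geodesics there. By local finiteness, elements of $U$ that are boundedly close in $H$ are at bounded distance in this tree.

Subsection \ref{twists} applies to $U$ with no peripheral subgroups. It defines $k_C(u,u')$ for each maximal cyclic subgroup $C\neq1$ of $U$, and a twist that we denote by $\theta^U$. These $C$ are exactly the non-trivial intersections $U\cap E$ with $E$ elementary in $H$. Indeed such an intersection is cyclic, and $E$ contains all roots of its non-trivial elements.

\subsection{Comparison of geodesics}
\begin{lemma}\label{cosets}
The cosets $Y=gP$ meeting $U^\sigma$ form finitely many $U$-orbits. For each of them, $Y\cap U^\sigma$ is a finite union of orbits of the cyclic group $U\cap gPg^{-1}$.
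\end{lemma}
\begin{proof}
Some $U$-translate of $Y$ meets $B_H(\sigma)$. If $ue,u'e\in Y$ with $u,u'\in U$ and $e\in B_H(\sigma)$, then $u'u^{-1}\in gPg^{-1}$.
\end{proof}

Let $v_0,\dots,v_m$ be a geodesic with endpoints in $U$. Choose $u_i\in U$ that is $\sigma$-close to $v_i$, with $u_0=v_0$ and $u_m=v_m$. Translating by $u_i^{-1}$ and using Lemma \ref{cosets}, we obtain
\begin{equation}\label{steps}
u_i^{-1}u_{i+1}=c_i^{k_i}e_i,
\end{equation}
where $c_i,e_i$ lie in a fixed finite subset of $U$ and $c_i$ is parabolic or trivial.

\begin{lemma}\label{tree}
Every $v_i$ is $K$-close to a vertex of $[v_0,v_m]_U$.
\end{lemma}
\begin{proof}
By \eqref{steps}, two vertices of $[u_i,u_{i+1}]_U$ differ by an element $ec_i^ke'$ with $e,e'$ bounded. So they are joined in the relative Cayley graph by a path of bounded length, each vertex of which is boundedly close to one of its ends.

Let $b_i$ be the projection of $u_i$ to $[v_0,v_m]_U$ in the tree. For $0<i<m$, it lies on $[u_j,u_{j+1}]_U$ for some $j<i$, and on $[u_{j'},u_{j'+1}]_U$ for some $j'\geq i$. Then $j'-j=\dr(v_j,v_{j'})\leq K$, so $\dr(v_i,b_i)\leq K$.

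If $b_i\neq b_{i+1}$, both lie on $[u_i,u_{i+1}]_U$, and we join them by a path as above. The concatenation is a uniform quasi-geodesic from $v_0$ to $v_m$, whose vertices are boundedly close to $[v_0,v_m]_U$. Apply (R2).
\end{proof}

\subsection{Comparison of twists}
Let $E$ be elementary and $C=U\cap E$. Call $(C,E)$ \emph{exceptional} if $C\neq1$ and either $E$ is parabolic or $C\neq E$.

\begin{prop}\label{compare}
The following hold for all $u,u'\in U$.
\begin{enumerate}
\item If $C=1$, then $\theta_E(u,u')\leq K$.
\item If $E=\langle z\rangle$ is loxodromic and $C$ is generated by $c=z^m$ with $m\geq1$, then $m\leq K$ and $k_E(u,u')=m\,k_C(u,u')+O(1)$.
\item If $E$ is parabolic and $C=\langle c\rangle\neq1$, then $p_E(u)^{-1}p_E(u')=e\,c^{k_C(u,u')}e'$, with $e,e'$ in a finite subset of $H$ depending on $E$.
\item The exceptional pairs form finitely many $U$-conjugacy classes.
\end{enumerate}
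The constants in (1) and (2) do not depend on $E$.
\end{prop}

\begin{proof}
\textbf{Loxodromic subgroups.} Let $v$ be a vertex of the axis. By (R6), at least $\theta_E(u,u')-K$ consecutive points $z^iv$ lie in $U\cdot B_H(2\nu+\sigma)$. If $z^iv$ and $z^jv$ have the same second factor, then $z^{i-j}\in U$. This proves (1) for loxodromic $E$.

Assume $C\neq1$ and apply this to $c^{-N},c^N$ with $N$ large. We get $m\leq K$, and an element $b\in U$ that is $K$-close to $v$. By Lemma \ref{tree}, $[c^{-N},c^N]_U$ passes boundedly near $b$ for all large $N$. So $b$ is at bounded distance from the axis of $c$ in the tree.

Given $u\in U$, choose $k$ with $k_E(b,u)=mk+O(1)$. By (R6), there is a constant $K'$ such that $[u,c^N]$ has a vertex boundedly close to $c^{k+K'}b$ for large $N$. Likewise $[u,c^{-N}]$ has a vertex boundedly close to $c^{k-K'}b$. By Lemma \ref{tree}, the same holds for the geodesics in the tree. So the projection of $u$ to the axis of $c$ in the tree lies, up to a bounded error, between the projections of $c^{k-K'}b$ and $c^{k+K'}b$. That is, $k_C(b,u)=k+O(1)$. Subtracting the formulas for $u$ and $u'$ gives (2).

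Suppose $m\geq2$. After conjugating by $b^{-1}$, we may assume $|v|\leq K$. The point $zv$ is also $K$-close to $U$, so $z=u_1e$ with $u_1\in U$ and $|e|\leq2K$. Here $e\notin U$, because $z\notin U$. Now
\[
C\subset U\cap z^{-1}Uz=U\cap e^{-1}Ue .
\]
The last group is cyclic, so it equals $C$ by maximality. There are finitely many $e$, and $C$ determines $E$. This proves (4) for loxodromic $E$.

\textbf{Parabolic subgroups.} Let $Y$ be the peripheral coset preserved by $E$. If $\theta_E(u,u')$ exceeds the constant of (R3), then $Y$ meets $U^\sigma$, and $p_E(u),p_E(u')$ are $K$-close to $Y\cap U^\sigma$. If $C=1$, these sets $Y\cap U^\sigma$ have uniformly bounded diameter by Lemma \ref{cosets}. This proves (1).

If $C\neq1$, then $\theta_E(u,c^{\pm N})\to\infty$ for every $u\in U$. So $Y$ meets $U^\sigma$, which proves (4). From now on constants may depend on $E$. By Lemma \ref{cosets}, $p_E(u)$ is boundedly close to some $c^k$. By (R3) and Lemma \ref{tree}, both $[u,c^N]_U$ and $[u,c^{-N}]_U$ pass boundedly near $c^k$ for large $N$. Hence $k_C(1,u)=k+O(1)$, and (3) follows.
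\end{proof}

\begin{coro}\label{poly}
If the infinite cyclic subgroups of $H$ are at most polynomially distorted, then for all $u\in U$,
\[
\theta(u)\leq K(1+\theta^U(u)),\qquad\theta^U(u)\leq K(1+\theta(u))^D,\qquad|u|_U\leq K\ell(u)(1+\theta(u))^D .
\]
\end{coro}
\begin{proof}
The first two inequalities follow from Proposition \ref{compare}, since by (4) only finitely many parabolic elements $c$ need to be considered. For the third, \eqref{edges} gives $|c_i^{k_i}|\leq\theta(u)+K$ in \eqref{steps}. So $|k_i|\leq K(1+\theta(u))^D$ for each of the $\ell(u)$ steps.
\end{proof}

\section{Counting short powers}\label{sec6}
We now assume the hypotheses of Theorem \ref{comb} and generate $G$ by $X\cup\{t^{\pm1}\}$. Choose bases of $A$ and $B$ that correspond under $\varphi$, so that $\theta^B\circ\varphi=\theta^A$. The letter $U$ stands for $A$ or $B$.

\begin{prop}\label{short}
If $h\in H$ and $|h|_G\leq r$ with $r\geq1$, then $\theta(h)\leq Kr^D$ and $\ell(h)\leq(Kr^D)^r$.
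\end{prop}

Let $W$ be a word representing an element of $H$. Cut it after each prefix that represents an element of $H$. By considering the corresponding path in the Bass--Serre tree, we obtain
\begin{equation}\label{britton}
W=W_1\cdots W_m,
\end{equation}
where each $W_i$ is a letter of $X$, or is $tVt^{-1}$ with $V$ representing an element of $A$, or is $t^{-1}Vt$ with $V$ representing an element of $B$.

Corollary \ref{poly} allows a polynomial loss at each level of nesting in \eqref{britton}, which is too much. We therefore first measure twists in a way that loses only an additive constant.

\subsection{The cost of a twist}
Consider the groups $C$ and the loxodromic groups $E$ occurring in exceptional pairs for $A$ or $B$. By Proposition \ref{compare}(4), their $G$-conjugacy classes have a finite set of representatives $\mathcal Z$. For an infinite cyclic subgroup $Z\leq G$ and $k\in\mathbb Z$, define
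\[
\kappa_Z(k)=\begin{cases}|z_0^k|_G&\text{if $Z$ is conjugate to }\langle z_0\rangle\in\mathcal Z,\\ |k|&\text{if $Z$ is conjugate to no member of }\mathcal Z.\end{cases}
\]
These functions are even, subadditive and bounded by $K|k|$. They depend only on the $G$-conjugacy class of $Z$.

For $x,y\in H$, define the \emph{cost} of $(x,y)$ at an elementary subgroup $E$ to be $\kappa_E(k_E(x,y))$ if $E$ is loxodromic, and $|p_E(x)^{-1}p_E(y)|_G$ if $E$ is parabolic. Let $\kappa(h)$ be the supremum over $E$ of the costs of $(1,h)$. For $u\in U$ let $\kappa^U(u)=\sup_C\kappa_C(k_C(1,u))$.

\begin{lemma}\label{cost}
We have $|\kappa(u)-\kappa^U(u)|\leq K$ for $u\in U$, and $\kappa(h)\leq K|h|_G$ for $h\in H$.
\end{lemma}
\begin{proof}
Like twists, costs satisfy the triangle inequality and are equivariant, up to bounded errors. In particular $\kappa$ is bounded on $X$, and $\kappa(hh')\leq\kappa(h)+\kappa(h')+K$.

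Let $u,u'\in U$, let $E$ be elementary, and let $C=U\cap E$. If $C=1$, the cost of $(u,u')$ at $E$ is bounded by Proposition \ref{compare}(1). Otherwise we claim that it equals $\kappa_C(k)+O(1)$, where $k=k_C(u,u')$.

For a non-exceptional pair, this is Proposition \ref{compare}(2) with $m=1$. For exceptional pairs, equivariance lets us assume that $(C,E)$ belongs to a fixed finite list. Write $C=\langle c\rangle$. By Proposition \ref{compare}(2) and (3), the cost at $E$ is $|c^k|_G+O(1)$, and so is $\kappa_C(k)$. Here we use that only finitely many conjugating elements are needed to reach $\mathcal Z$. This proves the claim and the first assertion.

Since $C$ and $\varphi(C)$ are conjugate in $G$, we have $\kappa^B\circ\varphi=\kappa^A$. Hence $|\kappa(\varphi(a))-\kappa(a)|\leq2K$ for $a\in A$. Induction on $|W|$ in \eqref{britton} now gives $\kappa(h)\leq2K|W|$ whenever $W$ represents $h$.
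\end{proof}

\subsection{A gap among the short powers}
By Lemma \ref{cost}, there is $K_0\geq1$ with the following property. If $u\in U$ and $|u|_G\leq r$ with $r\geq 1$, then $\theta^U(u)$ belongs to
\[
M_r=\{0,1,\dots,\lfloor K_0r\rfloor\}\ \cup\bigcup_{\langle z_0\rangle\in\mathcal Z}\{k\geq0:|z_0^k|_G\leq K_0r\}.
\]
The hypothesis on relative growth is used only in the next lemma.

\begin{lemma}\label{gap}
For each $D_1\geq2$ there is $D_2$ such that, for all large $r$, some $N\in[K_0r,(K_0r)^{D_2}]$ satisfies $M_r\cap(N,N^{D_1}]=\varnothing$.
\end{lemma}
\begin{proof}
Choose an integer $D$ with $|Z\cap B_G(r)|\leq Kr^D$ for all $Z\in\mathcal Z$ and $r\geq1$. Put $m=2D+1$ and $N_j=(K_0r)^{D_1^j}$.

Suppose that $M_r$ meets $(N_j,N_{j+1}]$ for every even $j\leq2m|\mathcal Z|$. Then one group $\langle z_0\rangle\in\mathcal Z$ is responsible for $m$ of these intervals. We obtain positive integers $k_1,\dots,k_m$ with $k_{i+1}\geq rk_i$ and $|z_0^{k_i}|_G\leq K_0r$.

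The sums $\sum_ie_ik_i$ with integers $0\leq e_i\leq r-1$ are pairwise distinct. The corresponding powers of $z_0$ have length at most $mK_0r^2$. Hence $\lfloor r\rfloor^{2D+1}\leq K(mK_0r^2)^D$, which fails for large $r$. So one of the intervals misses $M_r$, and we take $N=N_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{short}]
We may assume $r$ large. Let $D$ be as in Corollary \ref{poly}, and let $N$ be given by Lemma \ref{gap} for $D_1=2D+2$. We prove by induction on $|W|\leq r$ that, if $W$ represents $h\in H$, then
\[
\theta(h)\leq KrN,\qquad\text{and}\qquad\theta^U(h)\leq N\ \text{ whenever }h\in U .
\]
By induction, the elements represented by the words $V$ in \eqref{britton} have twist at most $N$ in $A$ or in $B$. Conjugation by $t^{\pm1}$ preserves this bound. By Corollary \ref{poly}, each $W_i$ represents an element of twist at most $KN$ in $H$. Then \eqref{subadd} gives $\theta(h)\leq KrN$, with $K$ independent of $W$.

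If $h\in U$, Corollary \ref{poly} gives $\theta^U(h)\leq K(1+KrN)^D\leq N^{D_1}$, because $N\geq r$ is large. But $\theta^U(h)\in M_r$, and $M_r$ misses $(N,N^{D_1}]$. So $\theta^U(h)\leq N$. This closes the induction. Since $N\leq(K_0r)^{D_2}$, the first assertion follows.

Combine it with the last inequality of Corollary \ref{poly}. There is $\Lambda\geq2$, polynomial in $r$, such that $\ell(\varphi(a))\leq K|a|_A\leq\Lambda\ell(a)$ for $a\in A\cap B_G(r)$. The same holds for $\varphi^{-1}$. A second induction on \eqref{britton} gives $\ell(h)\leq\Lambda^{|W|}$.
\end{proof}

\section{Proof of the main theorems}\label{sec7}

\subsection{Proof of Theorem \ref{comb}}
Let $S_r=H\cap B_G(r)$. Then $\log|S_r|=O(r)$. By Proposition \ref{short}, both $\theta$ and $\log(2+\ell)$ are polynomially bounded on $S_r$. Theorem \ref{haag} gives
\[
T(S_r)\leq Kr^D .
\]

Consider a triangle $(x,y,z)$ with labels in $B_G(r)$. Let $v$ be the median of $xH,yH,zH$ in the Bass--Serre tree, viewed as a coset of $H$. Fix a shortest representative of each coset of $H$, and let $p,q,s$ be the representatives of $x^{-1}v,y^{-1}v,z^{-1}v$.

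Every path from $x$ to $y$ in the Cayley graph of $G$ meets $v$, and similarly for the other sides. So $p,q,s\in B_G(r)$, and the triangle $(xp,yq,zs)$ has its labels in $S_{3r}$. Given $x^{-1}y$, there are at most $r+1$ possibilities for $x^{-1}v$, hence for $(p,q)$. The same holds for the other labels. By Lemma \ref{centroid},
\[
T(B_G(r))\leq(r+1)^{3/2}T(S_{3r}).
\]
Lemma \ref{trilinear} shows that $G$ has property RD.

Now let $z\in G$ be non-trivial. If $z$ is hyperbolic on the Bass--Serre tree, then $\langle z\rangle$ is undistorted. Otherwise we may assume $z\in H$. Consider the twist at the elementary subgroup containing $z$. If $z$ is loxodromic, it gives $|k|\leq\theta(z^k)+K$. If $z$ is parabolic, it gives $|z^k|\leq\theta(z^k)+K_z$, and $|k|$ is polynomially bounded in $|z^k|$ by the hypothesis on $H$. In both cases Proposition \ref{short} bounds $|k|$ by a polynomial in $|z^k|_G$. \qed

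\subsection{Magnus splittings}\label{onerel}
A \emph{one-relator complex} is a finite connected graph with one disc attached along an immersed circuit $w$. A \emph{Magnus subgraph} is a connected subgraph omitting an edge of $w$. Its group is a Magnus subgroup for a suitable presentation \cite[Section 4]{KM}, and so it is free by the Freiheitssatz. The \emph{primitivity rank} $\pi(w)$ is the least rank of a subgroup of the fundamental group of the graph which contains $w$ as a non-primitive element. If there is none, $\pi(w)=\infty$.

We use the following results. In (M2)--(M4), $H$ is the group of a one-relator complex with relator $w$, and $U$ is the group of a Magnus subgraph.
\begin{enumerate}
\item[(M1)] A finitely generated torsion-free one-relator group has a finite \emph{hierarchy} $G=G_0>G_1>\dots>G_m$ with $G_m$ free. Each $G_i$ with $i<m$ is an HNN extension of $G_{i+1}$, whose associated subgroups are the groups of two Magnus subgraphs of a one-relator complex for $G_{i+1}$ \cite[Theorem 4.13 and Remark 4.14]{L1}.
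\item[(M2)] If $h\in H\setminus U$, then $U\cap hUh^{-1}$ is cyclic \cite{Ba}.
\item[(M3)] If $\pi(w)>2$, then $H$ is hyperbolic (\cite[Theorem 1.3]{LW} and \cite[Theorem 7.2]{L1}). Whenever $H$ is hyperbolic, $U$ is quasiconvex \cite[Theorem 4.7]{L2}.
\item[(M4)] If $\pi(w)=2$, then $H$ is hyperbolic relative to a two-generator subgroup $P$, which is independent of $U$ and may equal $H$. The group $U$ is relatively quasiconvex and meets every conjugate of $P$ in a cyclic group \cite[Theorem 4.1]{KM}.
\end{enumerate}
If $H$ is torsion-free, then $w$ is not a proper power, so $\pi(w)\geq2$. Hence, at each step of (M1), the base group has a relatively hyperbolic structure for which both associated subgroups are of Magnus type.

\subsection{Proof of Theorem \ref{main}}
The implication (1)$\Rightarrow$(2) was recalled in the introduction, and (2)$\Rightarrow$(3) and (4)$\Rightarrow$(3) are immediate. It remains to show that (3) implies (1) and (4).

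If $G$ has torsion, it is hyperbolic \cite{Ne}, and both conclusions hold. Otherwise we argue by induction on the length of a hierarchy (M1). Free groups satisfy (1) and (4).

For the inductive step, write $G$ as an HNN extension of $H=G_1$. Since $B_H(r)\subset B_G(Kr)$, condition (3) passes to $H$. By induction, $H$ satisfies (1) and (4). By Subsection \ref{onerel}, the hypotheses of Theorem \ref{comb} hold. So $G$ satisfies (1) and (4). \qed

\section{A remark about Baumslag--Solitar relations}\label{sec8}
A torsion-free group is \emph{balanced} if $gz^mg^{-1}=z^n$ with $z\neq1$ implies $|m|=|n|$. Groups with property RD are balanced. Indeed, if such a relation holds with $|m|<|n|$, then $z^k=gz^{m\lfloor k/n\rfloor}g^{-1}z^{O(1)}$. Iterating gives $|z^k|_G=O(\log(2+|k|))$, so $\langle z\rangle$ has exponential relative growth. When the base is hyperbolic, the converse holds.

\begin{theorem}\label{balanced}
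Let $G$ be an HNN extension of a torsion-free hyperbolic group $H$ over subgroups of Magnus type, where $\mathcal P=\varnothing$. Then $G$ has property RD if and only if it is balanced. In that case its cyclic subgroups are undistorted.
\end{theorem}
\begin{proof}
Assume $G$ balanced. Call two members of $\mathcal Z$ equivalent if they contain conjugate non-trivial elements, and choose a member $\langle z_1\rangle$ in each class. If $\langle z\rangle\in\mathcal Z$ and $z^m$ is conjugate to $z_1^n$ with $mn\neq0$, put $\omega(\langle z\rangle)=|n/m|$. This is well defined because $G$ is balanced. Extend $\omega$ by conjugation, and give it the value $1$ on all other infinite cyclic subgroups.

The function $\omega$ takes finitely many positive values, and $\omega(C)=[E:C]\,\omega(E)$ for every exceptional pair. There are no parabolic subgroups, so the proof of Lemma \ref{cost} applies with $\kappa_Z(k)=\omega(Z)|k|$. It gives $\theta(h)\leq K|h|_G$ on $H$. As in Section \ref{sec7}, all cyclic subgroups of $G$ are then undistorted, and Theorem \ref{comb} applies.
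\end{proof}

By (M2) and (M3), Theorem \ref{balanced} covers every torsion-free one-relator group that has a Magnus splitting with hyperbolic base. For the remaining torsion-free one-relator groups, we do not decide here whether being balanced already implies the equivalent conditions of Theorem \ref{main}.

\end{document}
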